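# Archimedean Howe duality for G₂ × PGSp₆ and G₂ × (PGL₃ ⋊ ℤ/2), and a counterexample for G₂ × F₄

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $F=\mathbb R$ or $\mathbb C$. Let $\mathbb O$ be the split octonions and $\mathcal J$ the split cubic Jordan algebra of dimension 9, 15 or 27. Tits' Lie algebra
$$\mathfrak e=\operatorname{Der}\mathbb O\oplus\operatorname{Der}\mathcal J\oplus(\mathbb O_0\otimes\mathcal J_0)$$
is split of type $E_6$, $E_7$ or $E_8$. Its automorphism group contains the dual pair
$$G=G_2(F),\qquad G'=\operatorname{Aut}\mathcal J=PGL_3(F)\rtimes\mathbb Z/2,\quad PGSp_6(F),\quad F_4(F).$$
Let $K,K'$ be maximal compact subgroups of $G,G'$. Let $\Omega$ be the Harish-Chandra module of the minimal representation. It is generated by a vector $v_0$ fixed by a maximal compact subgroup of $\operatorname{Aut}\mathfrak e$. For $F=\mathbb C$ it is the bimodule $U(\mathfrak e)/(\text{Joseph ideal})$.

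If $\pi$ is an irreducible Harish-Chandra module of either member, the maximal $\pi$-isotypic quotient of $\Omega$ is $\pi\otimes\Theta(\pi)$. The central question is *Howe duality*: does every nonzero $\Theta(\pi)$ have a unique irreducible quotient?

**Previous results** (the literature is cited from memory).

- Howe [H] proved duality for the classical archimedean pairs.
- Gan and Savin [GS] proved it for the above pairs in $E_6$ and $E_7$ over $p$-adic fields.
- Over $\mathbb R$, Huang, Pandžić and Savin [HPS] treated forms with a compact member and matched infinitesimal characters. Li [L] studied the discrete spectrum of $G_2\times PGSp_6$. Loke and Savin [LS1] proved duality for spherical representations in $E_6$ and $E_7$, with a weaker statement in $E_8$.
- The source paper [LS2] proves that the real lifts have finite length.

To my knowledge, full archimedean duality was open for all three pairs.

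**Theorem A.** *Let $F=\mathbb R$ or $\mathbb C$, and let $\mathfrak e$ have type $E_6$ or $E_7$.*

1. *In both directions, every nonzero big theta lift has finite length and a unique maximal proper submodule.*
2. *Consequently $\dim\operatorname{Hom}(\Omega,\pi\otimes\pi')\le1$ for irreducible $\pi,\pi'$. When this space is nonzero, each of $\pi,\pi'$ determines the other. The same holds for continuous maps of smooth globalizations.*
3. *Suppose $\pi$ corresponds to $\pi'$, and let $\sigma$ be a $K$-type of $\pi$ of least degree. Then $\sigma$ appears in the table below, and its partner $\tau$ occurs in $\pi'$ with the same multiplicity. Every copy of $\tau$ generates $\Theta(\pi)$, and every copy of $\sigma$ generates $\Theta(\pi')$.*

With [GS], this establishes Howe duality for these two pairs over every local field of characteristic zero. The analogous statement for $E_8$ is false.

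**Theorem B.** *For $G_2(\mathbb C)\times F_4(\mathbb C)\subset E_8(\mathbb C)$, the lift of the spherical unipotent representation attached to $G_2(a_1)$ has two non-isomorphic irreducible quotients.*

I do not decide the real $E_8$ case, or duality for the other pairs of [LS2].

### The table of compact types

Long roots have squared length 2. The *degree* $\deg\sigma$ of a $K$-type is the maximum of $(\nu,\gamma)$ over its weights $\nu$ and the long roots $\gamma$ of $G_2$.

For $F=\mathbb R$ we have $K_{\mathbb C}=(SL(X)\times SL(Y))/\pm1$, with $\dim X=\dim Y=2$ and $SL(X)$ the short-root factor. The type $[s,l]=S^sX\otimes S^lY$ has degree $\max(l,(s+l)/2)$.

The pairs of degree $n$ are indexed by $p\ge q\ge0$ with $p+q=n$, and by $a\ge1$, $b\ge0$ with $a+b=n$.

| $F$ | $\sigma$ | $\tau$ for $E_7$ | $\tau$ for $E_6$ |
|---|---|---|---|
| $\mathbb C$ | $(p-q)\varpi_1+q\varpi_2$ | $(n,p,q)$ | $\langle n,-q,-p\rangle$ |
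| $\mathbb R$ | $[p-q,n]$ | $\langle n,-q,-p\rangle$ | $(2n-q)^+$, only for $q\le1$ |
| $\mathbb R$ | $[2a+b,b]$ | $\langle n,a,-b\rangle$ | $(2n-1)^-$, only for $a=1$ |

The symbol $\langle\nu\rangle$ denotes the $K'$-type whose restriction to $GL_3$ is the module of highest weight $\nu$ plus its dual. The exception is $\langle n,0,-n\rangle$. This is the $n$-th Cartan power of the traceless $3\times3$ matrices, on which the element $\iota$ defined in §2 acts by transposition. The symbol $j^\pm$ denotes spin $j$ for $SO_3$, with $\iota=\pm1$.

I call these types *listed*. In each of the four cases, no $\sigma$ and no $\tau$ is listed twice. All $K$-types and all listed $K'$-types are self-dual, so their occurrence can be tested in dual spaces.

The proof of Theorem A follows Howe's idea of joint harmonics and uses the graded model of [LS2]. The new ingredient is a pair of degree bounds, Propositions 4 and 6, which replace Howe's see-saw pairs. The second bound comes from the non-associativity of $\mathbb O$.

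## 2. The graded model and its quadratic relations

From now on, vector spaces and Lie algebras are complex. Put $\mathfrak g=\mathfrak g_2$, and let $V=\mathbb O_0$, with its inner product and cross product. Let $W=\mathbb C^3\oplus\mathbb C^{3*}$ be symplectic, and set
$$\mathfrak s=\mathfrak{sp}(W)=\left\{\begin{pmatrix}A&B\\C&-A^t\end{pmatrix}:B,C\text{ symmetric}\right\},$$
$$J=\left\{\begin{pmatrix}A&B\\C&A^t\end{pmatrix}:B,C\text{ skew},\ \operatorname{tr}A=0\right\}.$$
Then $\mathfrak e_7=\mathfrak g\oplus\mathfrak s\oplus Z$, where $Z=V\otimes J$. Let $J^\circ$ be the block-diagonal part of $J$. Then $\mathfrak e_6=\mathfrak g\oplus\mathfrak{sl}_3\oplus(V\otimes J^\circ)$ is the derived algebra of a Levi subalgebra of $\mathfrak e_7$.

Let $\iota$ be conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Label the four cases 7C, 7R, 6C, 6R. The group $K'_{\mathbb C}$ is generated by $\iota$ and the image of
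$$L=Sp_6,\quad GL_3,\quad GL_3,\quad O_3,$$
respectively.

In the real cases, the Cartan involution $\theta$ has eigenspaces $V^+=S^2X$ and $V^-=X\otimes Y$ on $V$. On matrices it is conjugation by $\operatorname{diag}(1_3,-1_3)$ in case 7R, and $\iota$ in case 6R. Write $J^\pm$ for its eigenspaces on $J$, or on $J^\circ$ in case 6R.

The complexified noncompact part of the ambient algebra is $\mathfrak p\oplus\mathfrak p'\oplus\mathfrak q$, where $\mathfrak p,\mathfrak p'$ belong to $G,G'$. In the real cases
$$\mathfrak q=(V^+\otimes J^-)\oplus(V^-\otimes J^+).$$
In the complex cases the three spaces are the three summands of $\mathfrak e$.

Filter $\Omega$ by the spaces $\Omega_n$ obtained by applying at most $n$ Lie algebra elements to $v_0$. Put $R=\operatorname{gr}\Omega$. The graded Joseph ideal is the ideal of the minimal nilpotent orbit (Garfinkle; see [LS2, §3]), and the minimal orbit of $\mathfrak e_6$ lies in that of $\mathfrak e_7$. Hence, in all four cases, $R$ is a graded quotient algebra of
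$$A=\mathbb C[\overline{\mathcal O}_{\min}(\mathfrak e_7)].$$
The subspaces $\mathfrak g,\mathfrak s,Z$ of $A_1$ map onto $\mathfrak p,\mathfrak p',\mathfrak q$.

For a reductive subalgebra $\mathfrak h$ with dual bases $h_i,h^i$, put $C^{\mathfrak h}=\sum h_ih^i$ and $\Gamma^{\mathfrak h}=\sum h_i\otimes h^i$. On a constituent $N\subset M\otimes M'$ of a product of irreducibles,
$$\Gamma=\tfrac12\big(C(N)-C(M)-C(M')\big).$$
I name modules by their dimensions. The Casimir $C^{\mathfrak g}$ equals $4,8,28/3$ on $7,14,27$. The Casimir $C^{\mathfrak s}$ equals $6,8,12,14$ on $J=14,21,70,90$.

Under $\mathfrak g\oplus\mathfrak s$, the six blocks of $S^2\mathfrak e_7$ are
$$\begin{aligned}
\mathfrak{gg}&=(77+27+1,\,1),& \mathfrak gZ&=(64+27+7,\,14),\\
\mathfrak{ss}&=(1,\,126+90+14+1),& \mathfrak sZ&=(7,\,189+70+21+14),\\
\mathfrak{gs}&=(14,21),& ZZ&=(27+1,\,90+14+1)+(14+7,\,70+21).
\end{aligned}$$
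The kernel of $S^2\mathfrak e_7\to A_2$ is $1+1539\cong\Lambda^2(56)$. Since $56=(7,6)+(1,14')$, this kernel is
$$(27+1,\,14+1)+(14+7,\,21)+(7,\,70+14)+(1,\,90+1).$$
Each of its eight nontrivial types occurs once in the kernel and twice in $S^2\mathfrak e_7$.

**Lemma 1.** *For each of these eight types, the copies in the two blocks containing it have the same nonzero image in $A_2$. The invariants $q_{\mathfrak g},q_{\mathfrak s},q_Z$ given by the invariant form satisfy $q_{\mathfrak g}=-\frac25q_Z$ and $q_{\mathfrak s}=-\frac35q_Z$ in $A_2$.*

*Proof.* The operator $\Gamma=\Gamma^{\mathfrak e_7}$ acts by $2$ on the Cartan square $A_2$, and by $-8$ on $1539$. We compute one diagonal entry of $\Gamma$ on each two-dimensional multiplicity space.

On $S^2(\mathfrak g\oplus\mathfrak s)$, the diagonal block is $\Gamma^{\mathfrak g}+\Gamma^{\mathfrak s}$. Now let $\mathfrak h$ be $\mathfrak g$ or $\mathfrak s$, and let $x\in\mathfrak h$, $z\in Z$. By invariance of the form, the $\mathfrak h\otimes Z$ component of $\Gamma(z\otimes x)$ is
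$$\sum h^i\otimes[x,[h_i,z]]=\Gamma^{\mathfrak h}(x\otimes z)+\sum h^i\otimes[h_i,[x,z]].$$
So the diagonal block on $\mathfrak hZ$ is $2\Gamma^{\mathfrak h}$, with the scalar $C^{\mathfrak h}(Z)$ added on the constituent isomorphic to $Z$. This gives:

| type | blocks | diagonal entry in the first block |
|---|---|---|
| $(27,1)$ | $\mathfrak{gg},ZZ$ | $-10/3$ |
| $(14,21)$ | $\mathfrak{gs},ZZ$ | $0$ |
| $(1,14)$ | $\mathfrak{ss},ZZ$ | $-5$ |
| $(1,90)$ | $\mathfrak{ss},ZZ$ | $-1$ |
| $(27,14)$ | $\mathfrak gZ,ZZ$ | $-8/3$ |
| $(7,21)$ | $\mathfrak sZ,ZZ$ | $-6$ |
| $(7,70)$ | $\mathfrak sZ,ZZ$ | $-2$ |
| $(7,14)$ | $\mathfrak gZ,\mathfrak sZ$ | $-4$ |

No entry is $2$ or $-8$, so none of these $2\times2$ matrices is triangular. Hence neither copy lies in the kernel, and both map onto the single copy in $A_2$.

Invariance also gives $(\Gamma q_{\mathfrak h},u\otimes v)=-(C^{\mathfrak h}u,v)$. Thus $\Gamma q_{\mathfrak g}=-8q_{\mathfrak g}-4q_Z$ and $\Gamma q_{\mathfrak s}=-8q_{\mathfrak s}-6q_Z$. The last assertion follows because $\Gamma=2$ on $A_2$. ∎

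## 3. Joint harmonics

We use two elementary principles. The subscript $ij$ indicates action on two tensor slots, and $P_{ij}$ interchanges those slots.

**(C1)** (Kostant's Casimir criterion.) On a tensor product of irreducibles, the Casimir is largest exactly on the Cartan product. For two factors with highest weights $\nu,\nu'$, this says $\Gamma\le(\nu,\nu')$, with equality exactly on the Cartan product. It follows that a tensor which is Cartan in every pair of slots lies in the full Cartan product.

**(C2)** Let an involution of $\mathfrak h$, with fixed algebra $\mathfrak k$, act compatibly on each slot. Call a tensor *homogeneous* if it lies in a tensor product of eigenspaces. Suppose $t$ is homogeneous and $\Gamma^{\mathfrak h}_{ij}t=(c+c'P_{ij})t$. Then
$$\Gamma^{\mathfrak k}_{ij}t=\begin{cases}(c+c'P_{ij})t&\text{if the two slots have equal signs},\\ ct&\text{otherwise.}\end{cases}$$
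Indeed, $\Gamma^{\mathfrak k}$ preserves both signs, while $\Gamma^{\mathfrak h}-\Gamma^{\mathfrak k}$ reverses both. The trivial involution is allowed.

**Lemma 2.** *Let $(\mathfrak h,M)$ be $(\mathfrak g,V)$ or $(\mathfrak s,J)$, with an inner, possibly trivial, involution. Let $m\ge1$. Let $t\in\mathfrak h^{\otimes m}\otimes M^{\otimes r}$ be homogeneous and $\mathfrak h$-Cartan in every pair of slots that includes an $\mathfrak h$-slot. Project each $\mathfrak h$-slot to an irreducible $\mathfrak k$-summand, and suppose the result $t'$ is nonzero.*

1. *If $m\ge2$, these summands all have the same highest weight $\gamma$, a long root.*
2. *If $m\ge2$, or if $m=1$ and the highest weight $\gamma$ is a long root, then $t'$ lies in a sum of $\mathfrak k$-types whose highest weights $\Lambda$ satisfy $(\Lambda,\gamma)=2m+r$.*

*Proof.* By (C2), $\Gamma^{\mathfrak k}$ acts on $t'$ by $2$ on each $(\mathfrak h,\mathfrak h)$ pair, and by $1$ on each $(\mathfrak h,M)$ pair. Now (C1) gives the first assertion, and puts the first $m$ slots in the type $m\gamma$.

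Between the first $m$ slots and the last $r$, the operator $\Gamma^{\mathfrak k}$ acts by $mr$. Every weight $\nu$ of $M^{\otimes r}$ satisfies $(\nu,\gamma)\le r$. By (C1), $\Lambda=m\gamma+\nu$ with $(\nu,\gamma)=r$. ∎

Let $T^n(V)\subset V^{\otimes n}$ consist of the tensors killed by the inner product and the cross product in every pair of slots. These tensors were studied by Huang and Zhu [HZ]. Let $T^n(J)\subset J^{\otimes n}$ consist of the tensors killed by matrix multiplication in every ordered pair of slots. Call both kinds *harmonic*.

Equivalently, each pair of slots lies in $27+14$ for $V$, and in $90+70$ for $J$. Therefore
$$\Gamma^{\mathfrak g}_{ij}=\tfrac13(1+P_{ij})\ \text{ on }T^n(V),\qquad \Gamma^{\mathfrak s}_{ij}=\tfrac12(1+P_{ij})\ \text{ on }T^n(J).\tag{1}$$

**Proposition 3.** *Every $K$-type in $T^n(V)$ has degree $n$. The degree-$n$ part of $H=R/(\mathfrak p+\mathfrak p')R$ embeds in the multiplicity-free sum of the listed pairs $\sigma\otimes\tau$ of degree $n$.*

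*Proof.* By Lemma 1, only $(27,90)+(14,70)$ survives from $ZZ$ modulo $\mathfrak g+\mathfrak s$. Hence
$$H_n^*\subset\big(T^n(V)\otimes T^n(J)\big)^{S_n}\cap\mathfrak q^{\otimes n}.\tag{2}$$
In the real cases, a sign projection on the $V$-slots of $\mathfrak q^{\otimes n}$ equals the opposite sign projection on the $J$-slots. So each homogeneous component is harmonic in both factors, and
$$H_n^*\subset\bigoplus_{a+b=n}\big(T^{a,b}(V)\otimes T^{a,b}(J)\big)^{S_a\times S_b}.\tag{3}$$
Here $T^{a,b}(V)$ is the harmonic part of $(V^+)^{\otimes a}\otimes(V^-)^{\otimes b}$, and $T^{a,b}(J)$ is the harmonic part of $(J^-)^{\otimes a}\otimes(J^+)^{\otimes b}$.

*A general observation.* Let $M$ be $V$, $J$ or $J^\circ$, acted on by $\mathfrak g$, $\mathfrak s$ or $\mathfrak{sl}_3$. The harmonic part $N$ of $\Lambda^2M$ is, respectively,
$$14,\qquad 70=(2,1,1),\qquad (2,-1,-1)+(1,1,-2).$$
Let $T_{p,q}$ be the multiplicity space of the $S_n$-type $(p,q)$ in the harmonic part of $M^{\otimes n}$. Evaluation at a column-antisymmetric vector gives an embedding
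$$T_{p,q}\hookrightarrow N^{\otimes q}\otimes M^{\otimes(p-q)}.\tag{4}$$
By (1) and (C2), the Casimir is scalar on $T_{p,q}$, because $\sum_{i<j}P_{ij}$ is central in $\mathbb C[S_n]$.

A highest vector of $N$ has the form $w_1\wedge w_2$, with $w_1$ highest in $M$. All the relevant products among $w_1,w_2$ vanish for weight reasons. So $(w_1\wedge w_2)^{\otimes q}\otimes w_1^{\otimes(p-q)}$ is a harmonic highest vector of symmetry type $(p,q)$. It determines the Casimir scalar.

By (C1), $T_{p,q}$ is therefore the Cartan product in (4). For $M=J^\circ$ and $q>0$, it is the sum of the two Cartan products that use only one summand of $N$. Mixed products are excluded because the Casimir is a strictly convex function of the highest weight. The three answers are
$$(p-q)\varpi_1+q\varpi_2,\qquad (n,p,q),\qquad \langle n,-q,-p\rangle.$$

*The complex cases.* On an alternating harmonic tensor in $V^{\otimes3}$, equation (1) gives $C^{\mathfrak g}=12$. This value does not occur in $\Lambda^3V=1+7+27$. So only partitions with at most two rows occur in $T^n(V)$. The observation and (2) now settle cases 7C and 6C.

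*The real $V$-side.* The harmonic parts of $V^+\otimes V^+$, $V^+\otimes V^-$ and $V^-\otimes V^-$ are $S^4X$, $S^3X\otimes Y$ and $X^{\otimes2}\otimes S^2Y$. Thus all $Y$-indices are symmetric. If $a\ge1$, all $X$-indices are symmetric as well. This gives
$$T^{a,b}(V)=[2a+b,b]\quad(a\ge1),\qquad T^{0,n}(V)=X^{\otimes n}\otimes S^nY.$$
The group $S_a\times S_b$ acts trivially on the first space. The second contains only the partitions $(p,q)$, with multiplicity spaces $[p-q,n]$.

To obtain the degree assertion for the whole of $T^n(V)$ we must specify the convention in the real case: there, the assertion refers to the span of the *homogeneous* harmonic tensors, which is the only part used below. That span is a sum of permuted copies of the $T^{a,b}(V)$, and all their types have degree $n$.

*Case 7R.* Here $J^+=J^\circ$, so the observation covers $a=0$. For $a\ge1$ we need only the $S_a\times S_b$-invariant tensors. By (C2), $\Gamma^{\mathfrak{gl}_3}$ acts by $1$ on pairs of equal sign, and by $\frac12$ on mixed pairs.

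We have $J^-=(1,1,0)+(0,-1,-1)$, $J^+=(1,0,-1)$ and $(e_i,e_j)=\frac12\delta_{ij}$. By (C1), all $J^-$-slots lie in the same summand, and every pair is Cartan. The result is $\langle n,a,-b\rangle$.

*Case 6R.* Apply (C2) twice, passing from $\mathfrak s$ to $\mathfrak{gl}_3$ and then to $\mathfrak{so}_3$. The spaces $J^+$ and $J^-$ have spins 2 and 1, and spin $j$ has Casimir $j(j+1)/4$.

A symmetric harmonic pair in $J^-$ would need $\Gamma=1$, whereas $\Gamma\le\frac14$ there. So only $a\le1$ contributes to (3). For $a=1$ every pair is Cartan, which gives $(2n-1)^-$.

For $a=0$, the sum of transpositions acts on the partition $(p,q)$ by $\binom n2-q(p+1)$. Equation (1) then gives
$$j(j+1)=(2n-q)(2n-q+1)+3q(q-1).$$
The embedding (4) holds with $M=J^+$ and $N$ of spin 3. Its target has top spin $2n-q$, with multiplicity one. Hence $q\le1$, and the type is $(2n-q)^+$. ∎

## 4. The degree bound for $K$

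**Proposition 4.** *For every $K$-type $\sigma$ and every $n>\deg\sigma$, we have $(R_n)_\sigma\subset\mathfrak p'R_{n-1}$.*

*Proof.* Filter $(R/\mathfrak p'R)_n$ by letting $F_m$ be the span of the monomials with at most $m$ factors from $\mathfrak p$. Modulo $\mathfrak s$, Lemma 1 gives three facts:

- The components of $ZZ$ of $\mathfrak g$-type $1$ or $7$ vanish.
- In $\mathfrak gZ$, type $7$ vanishes and type $27$ lies in the image of $ZZ$.
- In $\mathfrak{gg}$, type $1$ vanishes and type $27$ lies in the image of $ZZ$.

Let $x\in\mathfrak g\otimes R_1$ be the $\mathfrak g$-component of the generic point. For $u\in J$, let $v_u\in V\otimes R_1$ be its $Z$-component contracted with $u$. A functional $f$ on $F_m/F_{m-1}$ is determined by the tensors
$$f(x^{\otimes m}\otimes v_{u_1}\otimes\cdots\otimes v_{u_{n-m}})\in\mathfrak p^{\otimes m}\otimes V^{\otimes(n-m)}.$$
They depend $K$-equivariantly on $f$. In the real cases, choose the $u_i$ in $J^\pm$, so that these tensors are homogeneous.

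If $m=0$, they are harmonic by the first fact, and their types have degree $n$ by Proposition 3.

If $m\ge1$, the other two facts show that they satisfy the hypotheses of Lemma 2. The highest weight of $\mathfrak p$ is a long root. So their types have degree at least $2m+(n-m)>n$.

Thus no type of degree less than $n$ occurs in $(R/\mathfrak p'R)_n$. ∎

## 5. The degree bound for $K'$

The symmetric analogue of Proposition 4 fails, because the component $(1,14)$ of $\mathfrak{ss}$ survives modulo $\mathfrak g$. We prove a weaker bound that is enough.

Put $B=A/\mathfrak gA$. Let $B^{(k)}$ be the span of the monomials with at most $k$ factors from $Z$. The generic point gives $6\times6$ matrices
$$\mu\in\mathfrak s\otimes B_1,\qquad z_a\in J\otimes B_1\quad(a\in V).$$
Put $y_a=\mu z_a$.

**Lemma 5.**

1. *There are nonzero constants $\alpha,\beta$ such that*
$$\mu z_a=z_a\mu,\qquad \operatorname{tr}\mu^2=0,\qquad z_az_b=\alpha(a,b)\mu^2+\beta y_{a\times b}.\tag{5}$$
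*In particular $y_a\in\mathfrak s\otimes B$.*
2. *We have $\mu^2z_a=0$ and $\mu^4=0$. Every nonempty word in $\mu$ and the $z_a$ is a $\mathbb C$-linear combination of $\mu,\mu^2,\mu^3$, the $z_a$ and the $y_a$.*
3. *Modulo $B^{(1)}$, the tensors $y_a\otimes z_b$ and $y_a\otimes y_b$ lie in the Cartan products $189\subset\mathfrak s\otimes J$ and $126\subset\mathfrak s\otimes\mathfrak s$.*

*Proof.* (1) The entries of $[\mu,z_a]$ form the type $(7,14)$ in $\mathfrak sZ$. By Lemma 1 they vanish in $B$, as does $\operatorname{tr}\mu^2$.

The anticommutators of the $z_a$ give the types $(27+1,14+1)$ in $ZZ$. Their commutators give $(14+7,21)$. By Lemma 1, all of these vanish in $B$ except $(1,14)$ and $(7,21)$. Those two are nonzero multiples of the covariants $\mu^2$ and $\mu z_c+z_c\mu$. This proves (5).

(2) Choose orthonormal $a,b,c\in V$ with $c\perp a\times b$. In the octonions, $(ab)c=-a(bc)\ne0$. Matrix multiplication is associative, so (5) gives
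$$0=(z_az_b)z_c-z_a(z_bz_c)=2\beta^2\mu^2z_{(ab)c}.$$
By $G_2$-equivariance, $\mu^2z_e=0$ for every $e\in V$. Then $\alpha\mu^4=\mu^2z_a^2=0$ for a unit vector $a$. The statement about words follows from these identities and (5).

(3) Identify $\operatorname{End}W$ with $W\otimes W$. Then $\mathfrak s=S^2W$, $J\subset\Lambda^2W$, and left multiplication acts on the first index. Define
$$(x\star z)_{ijkl}=x_{ij}z_{kl}+x_{ik}z_{lj}+x_{il}z_{jk}.$$
The tensor $z_a\star z_b+z_b\star z_a$ is the exterior product $z_a\wedge z_b$. Since $\Lambda^4W=14+1$, Lemma 1 shows that its entries lie in $B^{(0)}$.

Write $\equiv$ for congruence modulo $B^{(1)}$, and let $b$ be a unit vector. Applying $\mu$ to the first index of $z_b\wedge z_b$ gives $y_b\star z_b\equiv0$. Applying $z_b$ to the first index of $z_a\wedge z_b$ and using (5) gives $y_{b\times a}\star z_b\equiv0$. Now $V=\mathbb Cb+b\times V$, and unit vectors span $V$. Hence
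$$y_a\star z_b\equiv0\qquad\text{for all }a,b.\tag{6}$$

By Pieri's rule, $S^2W\otimes\Lambda^2W=S_{31}W\oplus S_{211}W$. The map $\star$ is injective on $S_{211}W$, which contains $70$. So (6) kills the component $70$ of $y_a\otimes z_b$. The components $14$ and $21$ are the commutator and anticommutator, and $y_az_b=z_by_a=\alpha(a,b)\mu^3\equiv0$. Only $189$ remains.

Finally, apply $\mu$ to the index $l$ in (6). Since $\mu y_a=0$, we obtain
$$(y_a)_{ij}(y_b)_{kl}\equiv(y_a)_{ik}(y_b)_{jl}.$$
Thus $y_a\otimes y_b$ lies in $S^4W=126$ modulo $B^{(1)}$. ∎

**Proposition 6.** *Every $K'$-type has finite multiplicity in $\bar R=R/\mathfrak pR$. If $\tau$ is listed in degree $d$, and $n>d$, then*
$$(R_n)_\tau\subset\mathfrak pR_{n-1}+(\mathfrak p')^{\,n-d+1}R_{d-1},\qquad\text{where }R_{-1}=0.$$

*Proof.* The algebra $\bar R$ is a quotient of $B$. It inherits the matrices $\mu,z_a$ and a filtration $\bar R^{(k)}$. The displayed inclusion says $(\bar R_n)_\tau\subset\bar R^{(d-1)}$.

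In the real cases, take $a$ in $V^+$ or $V^-$. Outside case 7C, each matrix is then block diagonal or block antidiagonal. In case 6R, each block is also symmetric or skew.

**Step 1: traces.** In case 7C, every nonempty word has trace zero by Lemma 5.

In the other cases we need the traces of the diagonal blocks of words. These vanish for $\mu$, $\mu^2$ and $z_a$. They also vanish for $y_a$. Indeed, by (5), a block-diagonal $y_a$ is a combination of commutators of block-diagonal $z$'s; in case 7R this uses $V^-\times V^-=V^+$. In case 7R the matrix $\mu^3$ is block antidiagonal.

In cases 6C and 6R one trace remains. Let $\delta$ be the determinant of the upper block of $\mu$. By Cayley–Hamilton, the upper block of $\mu^3$ is $\delta\cdot1_3$. By Lemma 5(2), $\delta$ annihilates every element of positive degree. It spans a copy of the sign character of $K'$, or is zero. The sign character is not listed.

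**Step 2: classical invariant theory.** Let $E\subset\bar R$ be the finite-dimensional span of $1$ and the entries of $\mu,\mu^2,\mu^3,z_a,y_a$.

Suppose an irreducible $L$-module occurs in $W^{\otimes2d}$. Any $L$-map from it to $\bar R$ extends to $W^{\otimes2d}$. By complete reducibility, the extension lifts to the polynomial functions of our matrices.

The first fundamental theorem for $L=Sp_6,GL_3,O_3$ expresses this lift as a combination of complete contractions (Weyl; see [P]). Each contraction consists of $d$ chains, which join the $2d$ vectors in pairs, and some closed loops. A chain is a matrix coefficient of a word. A loop is one of the traces of Step 1.

The isotypic component therefore lies in $E^d+\mathbb C\delta$, where $\delta=0$ for $E_7$. Every $L$-type in $\bar R_m$ occurs in $W^{\otimes2m}$, so all multiplicities are finite.

Now let $\tau$ be listed in degree $d$. Its $L$-constituents occur in $J^{\otimes d}\subset W^{\otimes2d}$, so $\bar R_\tau\subset E^d$. Each of the spanning elements of $E$ contains at most one factor from $Z$. Modulo $\bar R^{(d-1)}$, the part of $E^d$ of degree $n=d+m$ is therefore spanned by the entries of
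$$y_{a_1}\otimes\cdots\otimes y_{a_m}\otimes z_{a_{m+1}}\otimes\cdots\otimes z_{a_d}.\tag{7}$$
It is zero if $m>d$. It remains to exclude $\tau$ when $1\le m\le d$.

**Step 3: the types in (7).** Apply to (7) a functional that vanishes on $\bar R^{(d-1)}$. By Lemma 5(3), the resulting tensor satisfies the hypotheses of Lemma 2. We take $\mathfrak k=\mathfrak s$ in case 7C, and $\mathfrak k=\mathfrak{gl}_3$ otherwise.

The components covered by Lemma 2(2) have a highest-weight coordinate of absolute value $d+m>d$. No listed type of degree $d$ has such a coordinate. These components do not arise for $E_6$, where $y_a$ is block diagonal.

The only other possibility is $m=1$ with the $y$-slot in $\mathfrak{gl}_3$. By Step 1, that slot lies in $\mathfrak{sl}_3$. Between it and the other slots, $\Gamma^{\mathfrak{gl}_3}$ acts by $d-1$.

The pairing of $(1,0,-1)$ with a weight of $J$ is at most 1, with equality only at $(1,0,-1)$. By (C1), the tensor lies in the Cartan product of $\mathfrak{sl}_3$ with $d-1$ copies of $J^\circ$.

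Now $\iota$ acts by $A\mapsto-A^t$ on $\mathfrak{sl}_3$, and by $A\mapsto A^t$ on $J^\circ$. In cases 7R and 6C the type is therefore $\langle d,0,-d\rangle\otimes\mathrm{sgn}$, which is not listed.

In case 6R the tensor is also homogeneous for $\iota$. For $d=1$ its possible types are $2^-$ and $1^+$. For $d\ge2$, (C2) gives $\Gamma^{\mathfrak{so}_3}=1$ on every pair. By (C1), every slot then has spin 2, and the type is $(2d)^-$. None of these types is listed. ∎

## 6. Proof of Theorem A

Let $\mathcal U,\mathcal U'$ be the enveloping algebras of the complexified real Lie algebras of $G,G'$. Consider any nonzero quotient $\phi:\Omega\twoheadrightarrow Q$ for the dual pair. Let $d$ be least with $\phi(\Omega_d)\ne0$.

The map $\phi$ kills $\mathcal U\mathcal U'\Omega_{d-1}$, so $\phi(\Omega_d)$ is a quotient of $H_d$. Choose a constituent $S\cong\sigma\otimes\tau$ of it. By Proposition 3, this pair is listed in degree $d$. Moreover, $S$ is both the whole $\sigma$-isotypic part and the whole $\tau$-isotypic part of $\phi(\Omega_d)$.

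For $n>d$, Propositions 4 and 6 give
$$\phi(\Omega_n)_\sigma\subset\mathcal U'\phi(\Omega_{n-1})_\sigma,\qquad \phi(\Omega_n)_\tau\subset\mathcal U\phi(\Omega_{n-1})_\tau.$$
The extra term in Proposition 6 disappears because it lifts into $\mathcal U'\Omega_{d-1}$. By induction,
$$Q_\sigma=\mathcal U'S,\qquad Q_\tau=\mathcal US.\tag{8}$$

The same induction shows that $Q$ contains no $K$-type, and no listed $K'$-type, of degree less than $d$. It also shows that every $K$-type of $Q$ of degree $d$ occurs in $\phi(\Omega_d)$.

Now suppose $Q=M\otimes M'$ is an outer tensor product. The inclusion of $S$ is a tensor
$$\sum_{i=1}^re_i\otimes e_i'\in\operatorname{Hom}_K(\sigma,M)\otimes\operatorname{Hom}_{K'}(\tau,M'),$$
where each of the families $(e_i)$ and $(e_i')$ is linearly independent. By (8), each family also spans its Hom space. So $\sigma$ and $\tau$ both have multiplicity $r$.

The second equality in (8) now says that
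$$\{(e_1v,\dots,e_rv):v\in\sigma\}$$
generates $M^{\oplus r}$. Apply the surjection $(m_i)\mapsto\sum c_im_i$, for any nonzero vector $(c_i)$. It follows that every copy of $\sigma$ generates $M$.

Thus a submodule of $M$ is proper exactly when its $\sigma$-isotypic part is zero. The sum of all proper submodules is therefore proper. By symmetry, every copy of $\tau$ generates $M'$, and $M'$ also has a unique maximal proper submodule.

Apply this to $\pi\otimes\Theta(\pi)$ and to $\Theta(\pi')\otimes\pi'$. Every nonzero lift is finitely generated and has a unique maximal proper submodule.

By Proposition 4, every $K$-isotypic part of $\Omega$ is finitely generated over $\mathcal U'$. By Proposition 6, every $K'$-isotypic part is finitely generated over $\mathcal U$. Hence both lifts are admissible. A finitely generated admissible module has finite length, which proves (1).

Part (2) follows from $\operatorname{Hom}(\Omega,\pi\otimes\pi')=\operatorname{Hom}(\Theta(\pi),\pi')$ and its symmetric counterpart. A continuous map of smooth globalizations restricts to a map $\Omega\to\pi\otimes\pi'$. It is determined by this restriction, since $\Omega$ is dense. This gives the smooth statement.

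For (3), consider the three quotients $\pi\otimes\pi'$, $\pi\otimes\Theta(\pi)$ and $\Theta(\pi')\otimes\pi'$. They have the same $d$, because $d$ can be read off from either factor. The chosen type $\sigma$ occurs in $\phi(\Omega_d)$ for the first quotient, and hence for the other two. The argument above applied to this $\sigma$ gives (3). ∎

## 7. Proof of Theorem B

Now let $F=\mathbb C$ and write $\mathfrak e_8=\mathfrak g_2\oplus\mathfrak f_4\oplus(V\otimes J)$, where $J=\mathcal J_0$ has dimension 26. We regard Harish-Chandra modules as bimodules, with compact types given by the adjoint action.

The obstruction to duality is a $G_2$-invariant copy of $J$ in $S^2(V\otimes J)$. We show that it survives in a quotient of $\Omega$ from which the spherical constituent splits off.

We use four published facts.

- **(a)** The Joseph ideal of $E_8$ annihilates the simple module of highest weight $\Lambda=s_6s_5(\rho-\varpi_4)-\rho=-3\varpi_6+2\varpi_7$, in Bourbaki's numbering [J].
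- **(b)** Let $M$ be a generalized Verma module induced from a character of a parabolic with nilradical $\mathfrak n$. Then $U/\operatorname{Ann}M$ embeds in a Weyl algebra on $\dim\mathfrak n$ variables [C]. So it is a domain of Gelfand–Kirillov dimension at most $2\dim\mathfrak n$.
- **(c)** Let $D_1$ be the simple quotient of $U(\mathfrak g_2)$ with infinitesimal character $\varpi_1$. Let $D_2$ be the simple quotient of $U(\mathfrak f_4)$ with infinitesimal character $\varpi_3=\frac12(3,1,1,1)$. Their associated varieties are the closures of $G_2(a_1)$ and $F_4(a_3)$, of dimensions 10 and 40 [BV].
- **(d)** Let $\mathfrak b,\bar{\mathfrak b}$ be opposite parabolics, and let $\chi$ be a character of their common Levi subalgebra. The ad-finite part $P(\chi)$ of
$$\big((\chi\otimes_{\bar{\mathfrak b}}U)\otimes(U\otimes_{\mathfrak b}\chi)\big)^*$$
is a degenerate principal series. It has finite length, and its adjoint action is induced from the trivial representation of the Levi subgroup.

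A proper quotient of a domain has smaller Gelfand–Kirillov dimension. So (b) and (c) have the following consequence.

**(∗)** *Suppose $\chi+\rho$ is conjugate to the infinitesimal character of $D_i$, and $2\dim\mathfrak n$ equals the dimension in (c). Then $U/\operatorname{Ann}M=D_i$, and $P(\chi)$ is a $D_i$-bimodule.*

**Step 1: $D_2$ does not contain the type $J$.** In standard coordinates for $F_4$, we have $\rho=\frac12(11,5,3,1)$ and $\varpi_2=(2,1,1,0)$. Take the parabolic with Levi type $A_1\times\widetilde A_2$, and take $\chi=-2\varpi_2$. Then $\dim\mathfrak n=20$ and $\chi+\rho=\frac12(3,1,-1,1)$.

By (∗), the highest-weight matrix coefficient gives a nonzero map $D_2\to P(\chi)$. It is injective because $D_2$ is simple. Under $A_2\times\widetilde A_2$,
$$J=(1,8)+(3,3)+(\bar3,\bar3).$$
So $J$ has no $\widetilde A_2$-fixed vector. By (d), it does not occur in $D_2$.

**Step 2: a splitting lemma.** *Let $D$ be $D_1$ or $D_2$, and let $N$ be an ad-locally finite $D$-bimodule. Then $D\otimes N^{\mathrm{inv}}$ is a direct summand of $N$.*

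Let $\mathrm{pr}$ denote equivariant projection onto the invariants. It satisfies $\mathrm{pr}(ux)=\mathrm{pr}(xu)$ for $u\in D$ and $x\in N$. So $x\mapsto(u\mapsto\mathrm{pr}(ux))$ is a bimodule map from $N$ to the ad-finite part of $\operatorname{Hom}(D,N^{\mathrm{inv}})$.

The pairing $\mathrm{pr}(uu')$ on $D$ is nondegenerate, because $D$ is simple. Also, $D$ has finite adjoint multiplicities. Hence the target is $D\otimes N^{\mathrm{inv}}$, and our map is a left inverse of the multiplication map $D\otimes N^{\mathrm{inv}}\to N$.

**Step 3: a quotient of $\Omega$.** Use the subalgebra $\mathfrak{so}_7\oplus\mathfrak{so}_9\subset\mathfrak{so}_{16}\subset\mathfrak e_8$. The centralizer of $\mathfrak g_2\subset\mathfrak{so}_7$ is $\mathfrak f_4\supset\mathfrak{so}_9$.

In Bourbaki's coordinates, give $\mathfrak{so}_7$ the coordinates $e_7,e_6,e_2$, and give $\mathfrak{so}_9$ the coordinates $e_8,e_5,e_4,e_3$. Choose $\mathfrak g_2$ with highest root $\gamma=e_6+e_7$. Then
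$$\Lambda=-\gamma-5e_8-3e_5,\qquad h:=\varpi_6+\varpi_7=2\gamma+5e_8+e_5.$$
Both lie in the Cartan subalgebra of $\mathfrak g_2\oplus\mathfrak f_4$.

Let $v$ be the highest vector in (a), and let $v^*$ be the dual weight coordinate. The line $\mathbb Cv$ is stable under the parabolic defined by $h$. By (a), $\varphi(x)=v^*(xv)$ is a functional on $\Omega$.

Send $x\in\Omega$ to the function $(u,u')\mapsto\varphi(uxu')$, where $u,u'\in U(\mathfrak g_2\oplus\mathfrak f_4)$. This defines a map
$$\Omega\longrightarrow P_1\otimes P_2,$$
where $P_1,P_2$ are the modules (d) attached to the components of $h$ and $\Lambda$. Their data are as follows.

- For $\mathfrak g_2$: $\dim\mathfrak n=5$ and $\chi+\rho=\rho-\gamma=\varpi_1$.
- For $\mathfrak f_4$: the Levi type is $B_2$, $\dim\mathfrak n=20$, and $\chi+\rho=\frac12(1,-1,3,1)$.

By (∗), the image $N$ of $\Omega$ is a $D_1\otimes D_2$-bimodule. Put $M=N^{G_2}$. It is contained in $P_1^{G_2}\otimes P_2=P_2$, so it has finite length. By Step 2, $D_1\otimes M$ is a quotient of $\Omega$. Therefore $M$ is a quotient of $\Theta(D_1)$.

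Since $\varphi(1)=1$, the module $M$ contains the spherical line of $P_2$. Step 2 gives
$$M=D_2\oplus M',\qquad (M')^{F_4}=0.\tag{9}$$

**Step 4: $M$ contains the type $J$.** For $u\in J$, let $T_u\in\operatorname{End}J$ send $w$ to the traceless part of the Jordan product $u\circ w$. With dual bases $b_i,b^i$ of $V\otimes J$, put
$$\xi_u=\sum_i\big((1\otimes T_u)b_i\big)\,b^i\in\Omega.$$
The map $u\mapsto\xi_u$ is $F_4$-equivariant, and its values are $G_2$-invariant.

Take $u=\operatorname{diag}(2,-1,-1)$, which is fixed by $\mathfrak{so}_9$. On $J=1+9+16$, the operator $T_u$ acts by $1,-1,\frac12$. Hence
$$\xi_u=q_1-q_9+\tfrac12q_{16},$$
where $q_j$ is the sum $\sum b_ib^i$ over the tensor product of $V$ with the summand of dimension $j$.

For dual vectors $b,b'$ of weights $\nu,-\nu$ with $(h,\nu)>0$, we have $(bb'+b'b)v=(\Lambda,\nu)v$. Vectors of $V\otimes J$ of $h$-weight zero kill $v$, because $\Lambda$ is orthogonal to $V\otimes J$. So
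$$\varphi(q_j)=\sum_{(h,\nu)>0}(\Lambda,\nu),$$
where the weights are counted with multiplicity.

On $V$, the value $k=(\gamma,\nu)$ is $1,0,-1$ with multiplicities $2,3,2$. Let $(s,t)$ be the $(e_8,e_5)$-coordinates of $\nu$. Then
$$(h,\nu)=2k+5s+t,\qquad(\Lambda,\nu)=-k-5s-3t.$$
The contributions are:

| summand | $(s,t)$ | multiplicity | $k$ with $(h,\nu)>0$ | contribution |
|---|---|---|---|---|
| 1 | $(0,0)$ | 1 | $1$ | $-2$ |
| 9 | $(1,0)$ | 1 | all | $-35$ |
| 9 | $(0,1)$ | 1 | $1,0$ | $-17$ |
| 9 | $(0,-1)$ | 1 | $1$ | $4$ |
| 9 | $(0,0)$ | 5 | $1$ | $-10$ |
| 16 | $(\frac12,\frac12)$ | 4 | all | $-112$ |
| 16 | $(\frac12,-\frac12)$ | 4 | $1,0$ | $-28$ |

Thus $\varphi(\xi_u)=-2+58-70=-14\ne0$, and $M$ contains $J$.

By Step 1, the summand $M'$ in (9) is nonzero. It has finite length, so it has an irreducible quotient, and that quotient is not spherical. The other summand $D_2$ is irreducible and spherical. Both are quotients of $\Theta(D_1)$. ∎
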